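\documentclass[reqno]{amsart}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{enumitem}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}  \newcommand{\Z}{\mathbb{Z}}  \newcommand{\Q}{\mathbb{Q}}
\newcommand{\rar}{\rightarrow}
\newcommand{\mc}{\mathcal}   \newcommand{\mr}{\mathrm}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Rectifiability of generalized polynomial sets]{Delone sets defined by generalized polynomials are bi-Lipschitz equivalent to a lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Delone subset of $\Z^d$ which is defined by finitely many inequalities, built from real constants, addition, multiplication, and the integer part, is bi-Lipschitz equivalent to $\Z^d$. The constants are arbitrary, and the distortion is bounded in terms of the dimension, the length of the formula, and the covering radius. The statement becomes false if division is allowed. We also prove that every Delone set of return times of an $\R^d$-nilflow to a semialgebraic section is bi-Lipschitz equivalent to $\Z^d$, which answers the question of Furstenberg and Gromov for these sets. The proofs rest on a new sufficient condition for a density to be the Jacobian of a bi-Lipschitz map.
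\end{abstract}

\maketitle

\section{Introduction}\label{sec.Intro}

We call a Delone set in $\R^d$ \textit{rectifiable} when it admits a bi-Lipschitz (BL) bijection onto $\Z^d$. The problem of deciding which Delone sets have this property goes back to Furstenberg, who met these sets as the return times of $\R^d$-actions to cross-sections, and to Gromov; the survey \cite{SmilSolo2026} describes its history. Non-rectifiable sets exist in every dimension $d\ge2$, by work of Burago and Kleiner \cite{BuraKlei1998} and McMullen \cite{McMu1998}, and they can even be repetitive \cite{CortNava2016}. These examples are produced by infinitely many successive choices. In contrast, primitive substitutions \cite{Solo2011} and linear repetitivity \cite{AlisCoroGamb2013} force rectifiability, and it is natural to ask whether a set given by a finite formula must be rectifiable.

So far this has been studied for linear formulas, that is, for cut-and-project sets, which are the return times of linear flows on tori. Burago and Kleiner \cite{BuraKlei2002} raised the problem, and showed that a Delone set is rectifiable if its relative discrepancies on cubes are summable over the dyadic scales. Their criterion applies under Diophantine conditions on the flow \cite{BuraKlei2002,HaynKellWeis2014,KoivLaga2025}. Haynes \cite{Hayn2026a} recently found a non-rectifiable cut-and-project set, whose window has infinitely many components. He then proved, with no Diophantine condition, that for planes in $\R^3$ a finite union of intervals always gives a rectifiable set \cite{Hayn2026b}, and Coronel \cite{Coro2026} proved the same for one interval, in codimension one and every dimension.

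In this paper we treat formulas of every degree. A \textit{generalized polynomial} is a function $\Z^d\rar\R$ obtained from the coordinates and from real constants by finitely many additions, multiplications, and applications of the integer part $\lfloor\cdot\rfloor$. A \textit{generalized polynomial set} is the set of solutions in $\Z^d$ of a finite Boolean combination of inequalities $u(n)>0$, where each $u$ is a generalized polynomial. The \textit{length} of such a formula is its number of symbols, with each real constant counted as one symbol. Three examples in $\Z^2$ are the sets given by
\[
\{\alpha m^2+\beta mn^3\}<\tfrac13,\qquad\{\alpha m\lfloor\beta n\rfloor\}<\{\gamma mn\},\qquad(m^2+n^2)\{\alpha mn\}\le m^2+\tfrac12n^2.
\]

\begin{theorem}\label{thm.Main}
Every relatively dense generalized polynomial set $\Lambda\subseteq\Z^d$ admits an $L$-BL bijection onto $\Z^d$, where $L$ depends only on $d$, the covering radius of $\Lambda$, and the length of a formula which defines $\Lambda$.
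\end{theorem}

The sets in this theorem need not be repetitive, and they need not have uniform density. The remaining operation of arithmetic cannot be added to the list, even if real constants are given up.

\begin{proposition}\label{prop.Division}
For $(m,n)\in\Z^2$ let $k(m,n)=m+(n^2+1)\left(1-\left\lfloor m/(n^2+1)\right\rfloor\right)$. Then
\[
\Lambda=\left\{(m,n)\in\Z^2: m\text{ is even, or }\{m/k(m,n)\}<1/2\right\}
\]
is a Delone set which is not rectifiable.
\end{proposition}

Theorem \ref{thm.Main} is a consequence of a dynamical result. Throughout the paper $G$ is a connected, simply connected nilpotent Lie group and $\Gamma$ is a lattice in $G$, so that $G/\Gamma$ is a compact nilmanifold. We identify $G$ with its Lie algebra by the exponential map, which gives a meaning to polynomial maps $\R^d\rar G$. We also fix an o-minimal expansion of the real field \cite{vdDr1998}, and \textit{definable} means definable in it, with parameters. Nothing in the proofs changes if the reader replaces this word by `semialgebraic'. A function $\Phi$ on $\R^p\times G/\Gamma$, with $p\ge0$, is \textit{tame} if $(x,y)\mapsto\Phi(x,y\Gamma)$ is definable on $\R^p\times B$ for every ball $B\subseteq G$. A set is tame if its indicator function is. A \textit{tame family} consists of the functions obtained from one tame function by fixing some of its real variables.

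\begin{theorem}\label{thm.Nil}
Each of the following sets is rectifiable, provided that it is a Delone set:
\begin{itemize}[itemsep=3bp]
\item[(i)] The set $\{n\in\Z^d:(n,g(n)\Gamma)\in S\}$, where $g:\R^d\rar G$ is a polynomial map and $S\subseteq\R^d\times G/\Gamma$ is tame.
\item[(ii)] The set of return times $\{t\in\R^d:\phi(t)z\in S\}$, where $\phi:\R^d\rar G$ is a continuous homomorphism, $z\in G/\Gamma$, and $S\subseteq G/\Gamma$ is tame.
\end{itemize}
\end{theorem}

The abelian case of part (ii) concerns cut-and-project sets. Write $\R^n=V\oplus V'$, with projections $\pi$ and $\pi'$. For $\theta\in\R^n$ and a bounded set $W\subseteq V'$, the set
\[
Y=\{\pi(z):z\in\theta+\Z^n,~\pi'(z)\in W\}
\]
consists of the $t\in V$ for which $t-\theta\in-W+\Z^n$. So we obtain the following statement.

\begin{corollary}\label{cor.CPS}
If $W$ is bounded and definable, and $Y$ is a Delone set in $V$, then $Y$ is rectifiable.
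\end{corollary}

This contains the positive results of \cite{Hayn2026b,Coro2026}, and it settles \cite[Introduction, Problem 3]{BuraKlei2002} for all semialgebraic bodies, in every codimension. The example in \cite{Hayn2026a} shows that tameness cannot be weakened to the condition that the boundary has measure zero.

Since our bounds do not depend on the coefficients of $g$, they survive a passage to continuous variables. This solves the prescribed Jacobian equation for a class of oscillating densities with no uniform modulus of continuity.

\begin{theorem}\label{thm.Jacobian}
Let $c>0$, let $\Phi:\R^d\times G/\Gamma\rar[c,1]$ be tame, and let $g:\R^d\rar G$ be a polynomial map of degree at most $D$. Then there is an $L$-BL homeomorphism $F$ of $\R^d$ with $|\det DF(x)|=\Phi(x,g(x)\Gamma)$ for almost every $x$, where $L$ depends only on $d$, $G/\Gamma$, $\Phi$, and $D$.
\end{theorem}

For example, for every real polynomial $p$ the function $2+\cos p(x)$ is the Jacobian of a BL homeomorphism of $\R^d$ whose distortion depends only on $d$ and $\deg p$.

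For a linear flow on a torus, a failure of equidistribution at some scale occurs at all places at once. For a nonlinear sequence it depends on the place. The scales at which $\{\alpha mn\}$ fails to be equidistributed near a point $(m,n)$ depend on the arithmetic of $\alpha m$ and $\alpha n$. We therefore do not take the worst error at each scale, and we instead add up errors along each chain of nested cubes separately. A second difficulty is that the boundary of the set $S$ may create sharp edges in the density, which remain visible over arbitrarily many scales.

The first ingredient of the proof is a criterion which allows for both of these effects (Proposition \ref{prop.Criterion}). Suppose that, for each $\epsilon$, the dyadic cubes can be grouped into trees so that, on each tree, either the density varies by at most $\epsilon$, or all of the cubes meet one Lipschitz graph. If no chain of cubes passes through more than $N(\epsilon)$ trees, and if $\sum_j2^{-j}N(2^{-j})<\infty$, then the density is the Jacobian of a BL map. The map is a composition of corrections supported on cubes, following \cite{RiviYe1996,McMu1998,BuraKlei2002}. The idea of crossing many scales with one correction, at a cost proportional to the oscillation of the density, appears in \cite{Hayn2026b}, where the correction is built from shears and continued fractions. Our trees are modeled on the corona decompositions of \cite{DaviSemm1993}.

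The second ingredient is the bound $N(\epsilon)=O(\log(1/\epsilon))$ for the sets above. By the quantitative equidistribution theorem of Green and Tao \cite{GreeTao2012}, along any chain of cubes the orbit is confined to a smaller subnilmanifold at most $\dim G$ times, up to rational and slowly varying factors. Between two of these events the density is an average of definable indicator functions, and it may have very many edges. We separate the edges with $\epsilon$-nets, as in the cutting lemmas of discrete geometry (see \cite{HausWelz1987,CherGalvStar2020}). A bounded number of Lipschitz graphs is enough to halve the weight of the edges which cross a cube.

Our bijections are constructed one orbit at a time, and we make no claim that they are equivariant. We also do not know whether Theorem \ref{thm.Nil}(ii) holds for all unipotent flows on compact homogeneous spaces.

The plan of the paper is as follows. In Section \ref{sec.Reduction} we derive Theorems \ref{thm.Main}, \ref{thm.Nil}, and \ref{thm.Jacobian} from a single statement about weights on $\Z^d$. In Section \ref{sec.Graph} we construct the correction attached to a Lipschitz graph, and in Section \ref{sec.Trees} we prove the criterion. Section \ref{sec.Counting} contains the equidistribution estimates, and in Section \ref{sec.Proof} we build the trees. Proposition \ref{prop.Division} is proved in Section \ref{sec.Division}.

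\noindent\textbf{Notation:} We use $|\cdot|$ for the Euclidean norm and for Lebesgue measure, $|\cdot|_\infty$ for the supremum norm, and $\{x\}=x-\lfloor x\rfloor$ for the fractional part. A map is \textit{$L$-BL} if it multiplies all distances by factors between $L^{-1}$ and $L$. A set $X\subseteq\R^d$ is \textit{relatively dense} if its covering radius $\sup_x\dist(x,X)$ is finite, and it is a \textit{Delone set} if, in addition, its separation (the infimum of the distances between distinct points) is positive. Cubes have sides parallel to the axes, and $\ell(Q)$ is the side length of $Q$. An \textit{integer cube} is a set $n+[0,2^k)^d$, with $n\in\Z^d$ and $k\ge0$ an integer. For $w:\Z^d\rar\R$ and an integer cube $Q$, we write $w_Q$ for the average of $w$ over $Q\cap\Z^d$. The \textit{$R$-grid} consists of the cubes $Rn+[0,R)^d$, $n\in\Z^d$. We write $a\ll b$ for $a=O(b)$, and $a\asymp b$ for $a\ll b\ll a$.

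\section{Reduction to a problem about weights on $\Z^d$}\label{sec.Reduction}

All of our positive results follow from the next theorem, which is proved in Sections \ref{sec.Graph}--\ref{sec.Proof}.

\begin{theorem}\label{thm.Weight}
Let $\Phi:\R^d\times G/\Gamma\rar[0,1]$ belong to a tame family, let $g:\R^d\rar G$ be a polynomial map of degree at most $D$, and put $w(n)=\Phi(n,g(n)\Gamma)$. Suppose that $R$ is a power of $2$, and that $w_Q\ge c>0$ for all integer cubes of side $R$. Then there is an $L$-BL homeomorphism $F$ of $\R^d$ such that
\begin{equation}\label{eqn.Volumes}
|F(Q)|=\sum_{n\in Q\cap\Z^d}w(n)\quad\text{for every cube $Q$ of the $R$-grid.}
\end{equation}
The constant $L$ depends only on $d,D,c,G/\Gamma$, and the tame family.
\end{theorem}

We will use two standard lemmas (cf. \cite{McMu1998,BuraKlei2002}).

\begin{lemma}\label{lem.Match}
Let $X\subseteq\R^d$ be a Delone set, and let $F$ be an $L$-BL homeomorphism of $\R^d$ with $|F(Q)|=\#(X\cap Q)$ for every cube $Q$ of the $R$-grid. Then there is a BL bijection $X\rar\Z^d$, whose constant depends only on $d,L,R$, and the separation of $X$.
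\end{lemma}
\begin{proof}
For $x\in X\cap Q$ and $n\in\Z^d$ let $a(x,n)=|F(Q)\cap(n+[0,1)^d)|/|F(Q)|$. Every row and column of this matrix has finitely many nonzero entries, with sum $1$. So the bipartite graph formed by the nonzero entries is locally finite and satisfies Hall's condition on both sides, and it has a perfect matching $x\mapsto n(x)$. We have that $|n(x)-F(x)|\le\sqrt d(LR+1)$. Since $F(X)$ and $\Z^d$ have positive separation, the bijection $F(x)\mapsto n(x)$ is BL, with a constant of the required form.
\end{proof}

\begin{lemma}\label{lem.Limit}
Let $F_k$ be $L$-BL maps into $\R^d$, with $F_k(0)=0$, whose domains contain any given ball for all large $k$. Then a subsequence converges locally uniformly to an $L$-BL homeomorphism $F$ of $\R^d$, and along it $|F_k(Q)|\rar|F(Q)|$ for every cube $Q$.
\end{lemma}
\begin{proof}
The Arzel\`a--Ascoli theorem gives an $L$-BL limit $F$. By invariance of domain, an $L$-BL image of an open ball of radius $r$ contains the open ball of radius $r/L$ about the image of the center. It follows that $F$ is onto, and that each point of $F(\mr{int}\,Q)$ lies in $F_k(Q)$ for all large $k$. A point outside $F(\overline Q)$ lies outside $F_k(Q)$ for all large $k$. Since $|F(\partial Q)|=0$, dominated convergence completes the proof.
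\end{proof}

\noindent\emph{Proof of Theorem \ref{thm.Nil}, assuming Theorem \ref{thm.Weight}:} Let $X$ be the set in question, and let $R\ge1$ be the least power of $2$ which exceeds twice its covering radius. Then every cube of side $R$ meets $X$. In case (i) we apply Theorem \ref{thm.Weight} with $\Phi=1_S$ and $c=R^{-d}$, followed by Lemma \ref{lem.Match}. The resulting constant depends only on $d,R,G/\Gamma$, the degree of $g$, and a tame family containing $1_S$.

In case (ii), suppose that every unit cube contains at most $k$ points of $X$, and for $y\in G/\Gamma$ put
\[
\Phi(y)=k^{-1}\min\left(k,~\#\{t\in[0,1)^d:\phi(t)y\in S\}\right).
\]
This function is tame, because $\phi$ and the group law are polynomial, and the existence of a given number of solutions $t$ is a first order condition. If $z=z_0\Gamma$ and $g(x)=\phi(x)z_0$, then $k\Phi(g(n)\Gamma)$ is the number of points of $X$ in $n+[0,1)^d$. Therefore Lemma \ref{lem.Match} applies to $k^{1/d}F$, where $F$ is given by Theorem \ref{thm.Weight}.\qed

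\smallskip
\noindent\emph{Proof of Theorem \ref{thm.Jacobian}, assuming Theorem \ref{thm.Weight}:} Write $\rho(x)=\Phi(x,g(x)\Gamma)$. The functions $(x,y)\mapsto\Phi(\delta x,y)$ form a tame family. So we may apply Theorem \ref{thm.Weight} to $w(n)=\rho(\delta n)$, with $\delta=2^{-k}$ and $R=1$, and $L$ does not depend on $k$. After rescaling and translating, we obtain $L$-BL homeomorphisms $F_k$ which fix $0$ and satisfy $|F_k(\delta n+[0,\delta)^d)|=\delta^d\rho(\delta n)$. On each ball $\rho$ is definable, hence continuous almost everywhere, and hence Riemann integrable. Therefore the limit given by Lemma \ref{lem.Limit} satisfies $|F(Q)|=\int_Q\rho$ for all dyadic cubes $Q$, and the result follows from the area formula.\qed

\smallskip
To deduce Theorem \ref{thm.Main} we need the representation of generalized polynomials on nilmanifolds, which is due to Bergelson and Leibman \cite{BergLeib2007}. We give a proof, since we need a version which includes unbounded functions and is uniform in the constants. Recall that $G$ has a basis in which the group law is a polynomial with rational coefficients, and in which $k\Z^m\subseteq\Gamma\subseteq k^{-1}\Z^m$ for some integer $k\ge1$ (see \cite[Chapter 5]{CorwGree1990}). A \textit{fundamental domain} is a subset of $G$ which contains exactly one point of each coset $y\Gamma$.

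\begin{lemma}\label{lem.Represent}
Let $u_1,\ldots,u_r$ be generalized polynomials. Then there are a nilmanifold $G/\Gamma$, a bounded semialgebraic fundamental domain $\Delta$, a polynomial map $g:\R^d\rar G$, and polynomials $p_i$ on $\R^d\times G$, such that
\[
u_i(n)=p_i(n,y(n)),\quad\text{where $y(n)$ is the point of $\Delta$ in $g(n)\Gamma$.}
\]
The data $G,\Gamma,\Delta$, and bounds for the degrees of $g$ and the $p_i$, can be chosen independently of the values of the constants in the expressions for the $u_i$.
\end{lemma}
\begin{proof}
For constants and coordinates take $G/\Gamma=\R/\Z$ and $g=0$. Direct products allow us to combine several functions, and to form their sums and products. So it is enough to represent $\lfloor u\rfloor$, when $u(n)=p(n,y(n))$ and $p$ has degree at most $D$.

Let $G$ act on polynomials on $G$ by $(a\cdot v)(y)=v(a^{-1}y)$, and let $V$ be the span of all translates of polynomials of degree at most $D$. This space is finite dimensional and invariant, and it is spanned by polynomials with rational coefficients. Since only the zero polynomial vanishes on $\Gamma$, the set $V_\Z=\{v\in V:v(\Gamma)\subseteq\Z\}$ is a $\Gamma$-invariant lattice in $V$. Put
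\[
\tilde G=V\rtimes G,\qquad\tilde\Gamma=V_\Z\rtimes\Gamma,\qquad(v,a)(v',a')=(v+a\cdot v',aa').
\]
An element $X$ of the Lie algebra of $G$ acts on $V$ by an operator $N_X$, which is nilpotent because $\exp(tN_X)$ is polynomial in $t$. By Engel's theorem $\tilde G$ is nilpotent. Its exponential map is $(v,X)\mapsto(\sum_{j\ge0}N_X^jv/(j+1)!,X)$, which is polynomial and has a polynomial inverse. So we may work in the coordinates $(v,a)$.

The lattice $V_\Z$ has a basis which consists of the constant $1$ and of polynomials vanishing at the identity $0\in G$. Let $\Pi$ be the set of combinations of this basis with coefficients in $[0,1)$, so that $v(0)\in[0,1)$ for $v\in\Pi$, and let
\[
\tilde\Delta=\{(y\cdot v,y):y\in\Delta,~v\in\Pi\}.
\]
Given $(v,a)\in\tilde G$, let $y$ be the point of $\Delta$ in $a\Gamma$. The elements of $(v,a)\tilde\Gamma$ whose second coordinate lies in $\Delta$ are $(v+y\cdot v',y)$, with $v'\in V_\Z$, and exactly one of them, say $(\tilde v,y)$, lies in $\tilde\Delta$. Thus $\tilde\Delta$ is a bounded semialgebraic fundamental domain, and $\tilde\Gamma$ is a lattice. Moreover
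\[
\tilde v(y)=v(y)+v'(0)\in v(y)+\Z\quad\text{and}\quad\tilde v(y)=(y^{-1}\cdot\tilde v)(0)\in[0,1),
\]
so that $\tilde v(y)=\{v(y)\}$. Now take $\tilde g(x)=(p(x,\cdot),g(x))$. If $(\tilde v_n,y(n))$ is the point of $\tilde\Delta$ in $\tilde g(n)\tilde\Gamma$, then $\lfloor u(n)\rfloor=p(n,y(n))-\tilde v_n(y(n))$. This is a polynomial, of bounded degree, in $n$ and $(\tilde v_n,y(n))$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm.Main}, assuming Theorem \ref{thm.Weight}:} By Lemma \ref{lem.Represent}, $\Lambda$ has the form in Theorem \ref{thm.Nil}(i), where $S$ is described on $\R^d\times\Delta$ by a Boolean combination of the inequalities $p_i>0$. Every ball in $G$ is covered by finitely many sets $\Delta\gamma$, $\gamma\in\Gamma$. So, as the coefficients of the $p_i$ vary, $1_S$ runs through a tame family. Apart from the values of the constants, there are only finitely many formulas of a given length. The theorem therefore follows from the bound recorded in the proof of Theorem \ref{thm.Nil}(i).\qed

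\section{Moving mass away from a Lipschitz graph}\label{sec.Graph}

By a \textit{$K$-graph} in a Euclidean space we mean the zero set of a $K$-Lipschitz function $\lambda$ which satisfies $\lambda(x+tu)=\lambda(x)+t$ for all $x$ and $t$, for some unit vector $u$. The graph of a $(K-1)$-Lipschitz function over a hyperplane is a $K$-graph.

Let $\sigma_0$ and $\sigma_1$ be positive functions on a cube $P$. A \textit{$\theta$-move} from $\sigma_0$ to $\sigma_1$ is an $\exp(\theta)$-BL homeomorphism of $\overline P$ which fixes $\partial P$ pointwise and pushes $\sigma_0\,\mr dx$ forward to $\sigma_1\,\mr dx$. Moves can be inverted, and under composition the values of $\theta$ add. Also, if $P$ is partitioned into finitely many cubes, then $\theta$-moves of the pieces fit together to form a $\theta$-move of $P$. To check the Lipschitz bound for this map, or for its inverse, cut a segment at the boundaries of the pieces.

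The aim of this section is the following result. The important point is that its constant does not depend on the range of sizes of the cubes.

\begin{proposition}\label{prop.Graph}
Let $E\subseteq\R^d$ be a $K$-graph, and let a cube $P$ be partitioned into finitely many cubes $Q$, each of which satisfies $\dist(Q,E)\le2\sqrt d\,\ell(Q)$. Suppose that $\rho:P\rar[c,1]$ is constant on each $Q$, that its mean is $\rho_P$, and that $|\rho-\rho_P|\le\eta$. Then there is an $O(\eta)$-move from $\rho$ to the constant $\rho_P$, where the implied constant depends only on $d,K$, and $c>0$.
\end{proposition}

Our moves come from Moser's flow method \cite{Mose1965}, in the following form.

\begin{lemma}\label{lem.Moser}
Let $\sigma_0,\sigma_1\ge c/2$ be Lipschitz functions on $\overline P$, and let $v$ be a Lipschitz vector field on $\overline P$ which vanishes on $\partial P$. Suppose that, almost everywhere,
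\[
\dive v=\sigma_0-\sigma_1\quad\text{and}\quad|Dv|+|v|\left(|\nabla\sigma_0|+|\nabla\sigma_1|\right)\le\theta.
\]
Then there is an $O_c(\theta)$-move from $\sigma_0$ to $\sigma_1$.
\end{lemma}
\begin{proof}
Put $\sigma_t=(1-t)\sigma_0+t\sigma_1$ and $v_t=v/\sigma_t$, and extend both by zero outside $\overline P$. The fields $v_t$ are $O_c(\theta)$-Lipschitz on $\R^d$. So the time one map of their flow is $\exp(O_c(\theta))$-BL, and it fixes every point outside the interior of $P$. We have that $\partial_t\sigma_t+\dive(\sigma_tv_t)=0$ in the sense of distributions. By uniqueness for the continuity equation with a Lipschitz field \cite[Section 8.1]{AmbrGiglSava2008}, the flow pushes $\sigma_0\,\mr dx$ forward to $\sigma_t\,\mr dx$.
\end{proof}

We produce the fields $v$ by sliding bumps, as in the Bogovski\u{\i} type formula of \cite{AcosDuraMusc2006}. A \textit{box} is a set $B=B(z,r)=z+[-r,r]^d$, and $r$ is its \textit{radius}. The function
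\[
\psi_B(x)=\frac{d+1}{(2r)^d}\max\left(0,~1-\frac{|x-z|_\infty}{r}\right)
\]
is supported on $B$ and has integral $1$. Suppose that, for each cube $Q$ of a finite partition of $P$, we are given boxes $B_Q(t)\subseteq\overline P$, $0\le t\le1$, whose centers and radii are affine functions of $t$. We call this a \textit{$C_0$-regular motion} if:
\begin{itemize}[itemsep=3bp]
\item[(a)] The cube $Q$ lies in the dilate of $B_Q(t)$ about its center by the factor $C_0$, for all $t$, and
\item[(b)] Whenever the interiors of $B_Q(t)$ and $B_{Q'}(t')$ meet, the ratio of their radii is at most $C_0$.
\end{itemize}

\begin{lemma}\label{lem.Slide}
Given a $C_0$-regular motion, a number $b>0$, and numbers $a_Q$ with $|a_Q|\le\eta\le1$, put
\[
\sigma_i=b+\sum_Qa_Q|Q|\,\psi_{B_Q(i)},\qquad i=0,1.
\]
Then $|\sigma_i-b|\ll\eta$. If $\sigma_0,\sigma_1\ge c/2$, then there is an $O(\eta)$-move from $\sigma_0$ to $\sigma_1$. The implied constants depend only on $d,C_0$, and $c$.
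\end{lemma}
\begin{proof}
Fix $Q$, write $B_Q(t)=B(z_t,r_t)$ and $V_Q=|z_1-z_0|+|r_1-r_0|$, and let
\[
v_{Q,t}(x)=\psi_{B_Q(t)}(x)\left(z_1-z_0+\frac{r_1-r_0}{r_t}(x-z_t)\right).
\]
Differentiating, we find that $\partial_t\psi_{B_Q(t)}=-\dive v_{Q,t}$. So $v=\sum_Qa_Q|Q|\int_0^1v_{Q,t}\,\mr dt$ is a Lipschitz field which vanishes on $\partial P$ and satisfies $\dive v=\sigma_0-\sigma_1$. Also $|v_{Q,t}|\ll V_Qr_t^{-d}$ and $|Dv_{Q,t}|\ll V_Qr_t^{-d-1}$.

Suppose that $x$ lies in the interior of one of the boxes, of radius $r$. By (b), all boxes with $x$ in their interior have radius $\asymp r$. By (a), the corresponding cubes $Q$ lie within distance $O(r)$ of $x$, so their total volume is $O(r^d)$. If $x$ lies in the interiors of both $B_Q(t)$ and $B_Q(t')$, then the centers and radii of these boxes differ by $O(r)$, so $V_Q|t-t'|\ll r$. Integrating in $t$ and summing over $Q$, we obtain
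\[
|\sigma_i(x)-b|\ll\eta,\qquad|\nabla\sigma_i(x)|\ll\eta/r,\qquad|v(x)|\ll\eta r,\qquad|Dv(x)|\ll\eta,
\]
for almost every such $x$. At almost every other point these four quantities vanish. The result now follows from Lemma \ref{lem.Moser}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.Graph}]
We gather the excess mass of each cube into a bump, move the bump away from $E$ until it is as large as the boundary of $P$ permits, and then move it to the center of $P$. Let $\lambda$ and $u$ be as in the definition of a $K$-graph, and put $\kappa=1/(8K\sqrt d)\le1/8$. For a cube $Q$ of the partition, with center $z$ and side $\ell$, let $\delta=\dist(z,\partial P)\ge\ell/2$. Let $u_Q=u$ if $\lambda(z)\ge0$, and $u_Q=-u$ otherwise. Writing $z_P$ for the center of $P$, define
\begin{gather*}
B^0_Q=\overline Q,\qquad B^1_Q=B(z+\ell u_Q/4,\,\kappa\ell),\\
B^2_Q=B(z+\delta u_Q/2,\,2\kappa\delta),\qquad B^3_Q=B^3=B(z_P,\,\ell(P)/4).
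\end{gather*}

\noindent\emph{Step 1: the three motions from $B_Q^i$ to $B_Q^{i+1}$ are $O(1)$-regular.} In the first motion the box stays in $\overline Q$ and has radius $\asymp\ell$, so (a) and (b) hold.

The boxes of the second motion are $B(z+\tau u_Q,4\kappa\tau)$, with $\ell/4\le\tau\le\delta/2$. They satisfy (a), and they lie in $B(z,3\delta/4)\subseteq\overline P$. On such a box $|\lambda|$ differs from $|\lambda(z)|+\tau$ by at most $4\kappa\tau K\sqrt d=\tau/2$. By hypothesis $|\lambda(z)|\ll\ell\ll\tau$. So the radius of the box is $\asymp|\lambda(x)|$ for each of its points $x$, and this gives (b).

At time $t$ of the third motion the box is $(1-t)B^2_Q+tB^3$. Since $\delta\le\ell(P)/2$, its radius is $\asymp\delta+t\ell(P)$. Each of its points $x$ satisfies $|x-z|_\infty\le\delta+t\ell(P)$. This gives (a), as well as the bound $\dist(x,\partial P)\le2\delta+t\ell(P)$. The distance to $\partial P$ is a concave function on $\overline P$, so we also have that $\dist(x,\partial P)\ge(1-t)\delta/4+t\ell(P)/4$. Therefore the radius is $\asymp\dist(x,\partial P)$, which gives (b).

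\noindent\emph{Step 2: collecting the mass.} Let $b\in[c,1]$, let $a_Q$ be the value of $\rho-b$ on $Q$, and put $\eta'=\max|a_Q|$. For $0\le i\le3$ let $\sigma_i=b+\sum_Qa_Q|Q|\psi_{B_Q^i}$. By Lemma \ref{lem.Slide} we have that $|\sigma_i-b|\le C_1\eta'$, with $C_1=O(1)$. Suppose that $\sigma_i\ge c/2$ for all $i$. On $\overline Q$ the field
\[
v(x)=-a_Q\,(x-z)\left(1-2|x-z|_\infty/\ell\right)
\]
vanishes on the boundary and has divergence $\rho-\sigma_0$. Since $|Dv|\ll\eta'$, $|v|\ll\eta'\ell$, and $|\nabla\sigma_0|\ll\eta'/\ell$, Lemma \ref{lem.Moser} applies on each $Q$, and it gives an $O(\eta')$-move from $\rho$ to $\sigma_0$. Following this by three applications of Lemma \ref{lem.Slide}, we obtain an $O(\eta')$-move from $\rho$ to
\[
\sigma_3=b+(\rho_P-b)|P|\,\psi_{B^3}.
\]

\noindent\emph{Conclusion.} If $C_1\eta\le c/2$, take $b=\rho_P$. Then $\sigma_i\ge c/2$ and $\sigma_3=\rho_P$, as required. Otherwise take $b=c$, so that $a_Q\ge0$ and $\sigma_i\ge c$. Step 2 gives an $O(1)$-move from $\rho$ to $\sigma_3$. When it is applied to the constant density $\rho_P$, it gives an $O(1)$-move from $\rho_P$ to the same function $\sigma_3$. We compose the first of these with the inverse of the second. Since $\eta\gg1$ in this case, the result is an $O(\eta)$-move.
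\end{proof}

\section{From trees to homeomorphisms}\label{sec.Trees}

An integer cube of side at least $2$ has $2^d$ \textit{children}, obtained by bisecting its sides. For an integer cube $P$, let $\mc D(P)$ be the set of cubes of side at least $2$ among $P$ and its descendants. A \textit{tree} is a set $T\subseteq\mc D(P)$ with a greatest element $Q_T$, called its \textit{top}, which contains every cube of $\mc D(P)$ lying between one of its members and $Q_T$. The \textit{leaves} of $T$ are the children of its members which do not belong to $T$, and they partition $Q_T$. A nonempty intersection of trees is a tree, whose top is the smallest of their tops. The \textit{depth} of a collection of trees is the largest number of them whose tops contain a common point.

Now let $w:\Z^d\rar[0,1]$. We write $\osc(T)$ for the largest value of $|w_Q-w_{Q'}|$, where $Q$ and $Q'$ range over the members and the leaves of $T$. We say that $T$ is \textit{$K$-thin} if there is a $K$-graph which meets the closure of every member of $T$. In particular a tree with one member is $K$-thin, for every $K\ge1$. An \textit{$(\epsilon,K)$-decomposition} for $w$ on $P$ is a partition of $\mc D(P)$ into trees $T$, each of which is $K$-thin or satisfies $\osc(T)\le\epsilon$.

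\begin{proposition}\label{prop.Criterion}
Let $w:\Z^d\rar[0,1]$, let $R$ be a power of $2$, and suppose that $w_Q\ge c>0$ for all integer cubes of side $R$. Suppose that, for every integer cube $P$ and every $j\ge1$, there is a $(2^{-j},K)$-decomposition for $w$ on $P$ of depth at most $N_j$, where
\[
N_*=\sum_{j\ge1}2^{-j}N_j<\infty.
\]
Then there is an $L$-BL homeomorphism $F$ of $\R^d$ which satisfies \eqref{eqn.Volumes}, where $L$ depends only on $d,K,c$, and $N_*$.
\end{proposition}

No relation is assumed between the decompositions for different values of $j$. This will allow us to work with one accuracy at a time.

\begin{proof}
Fix an integer cube $P$ with $\ell(P)>R$, and let $\mc D$ be the set of cubes in $\mc D(P)$ of side greater than $R$. Intersecting the trees of the $j$th decomposition with $\mc D$ gives a partition $\mc T_j$ of $\mc D$ with the same properties. We also let $\mc T_0=\{\mc D\}$, noting that $\osc(\mc D)\le1$.

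\noindent\emph{Merging the decompositions.} Choose $J\ge1$ so that $2^{-J}$ is smaller than every nonzero difference between two averages of $w$ over $P$ or its descendants. For $Q\in\mc D$ let $T_j(Q)$ be the tree of $\mc T_j$ which contains $Q$. Let $j(Q)$ be the least $j\le J$ with $\osc(T_j(Q))>2^{-j}$, or $J$ if there is no such $j$. The trees
\[
U=T_0(Q)\cap T_1(Q)\cap\cdots\cap T_{j(Q)}(Q),\qquad Q\in\mc D,
\]
form a partition $\mc U$ of $\mc D$. The number $j(Q)\ge1$ is constant on each $U$, and we call it the index of $U$. If $U$ has index $j$, then either $\osc(U)=0$, or $U$ is $K$-thin and $\osc(U)\le2^{1-j}$. The top of $U$ is the top of a tree in one of $\mc T_0,\ldots,\mc T_j$, and different members of $\mc U$ have different tops. Therefore, for every $x\in P$,
\begin{equation}\label{eqn.ChainSum}
\sum_{U\in\mc U:\,x\in Q_U}\osc(U)\le\sum_{j\ge1}2^{1-j}(1+N_1+\cdots+N_j)=2+4N_*.
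\end{equation}

\noindent\emph{Composing the moves.} For $U\in\mc U$, let $\rho_U$ be the function on $Q_U$ which equals $w_Q$ on each leaf $Q$ of $U$. It takes values in $[c,1]$. If $U$ is $K$-thin then the closure of the parent of each leaf meets one fixed $K$-graph. So Proposition \ref{prop.Graph} gives a $C\osc(U)$-move $\varphi_U$ from $\rho_U$ to the constant $w_{Q_U}$, with $C=C(d,K,c)$. If $\osc(U)=0$ we let $\varphi_U$ be the identity.

Let $\rho$ be the function on $P$ which equals $w_Q$ on each descendant $Q$ of side $R$. Every leaf of $U$ either has side $R$ or is the top of another tree $U'\in\mc U$. By induction on $\ell(Q_U)$ we define a move $f_U$ of $Q_U$, from $\rho$ to $w_{Q_U}$. We first apply $f_{U'}$ on each leaf of the second kind, and the identity on the other leaves, and then we apply $\varphi_U$. By the same induction $f_U$ is a $\theta$-move, where $\theta$ is the maximum over $x\in Q_U$ of $C\sum\osc(U')$, and the sum is over the $U'\in\mc U$ with $x\in Q_{U'}\subseteq Q_U$. Taking the tree with top $P$ and using \eqref{eqn.ChainSum}, we obtain a $C(2+4N_*)$-move $f_P$ from $\rho$ to $w_P$.

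\noindent\emph{Conclusion.} For $2^k\ge R$ take $P=[-2^k,2^k)^d$ and $F_k=w_P^{1/d}(f_P-f_P(0))$. Since $c\le w_P\le1$, these maps are $L$-BL with $L$ as in the statement. They satisfy \eqref{eqn.Volumes} for all cubes of the $R$-grid in $P$, and Lemma \ref{lem.Limit} completes the proof.
\end{proof}

\section{Counting on subnilmanifolds}\label{sec.Counting}

We will use two facts about definable families of sets, that is, families $Z_a=\{x:(a,x)\in Z\}$ with $Z$ definable.
\begin{itemize}[itemsep=3bp]
\item[(D1)] For every definable family of bounded subsets of $\R^k$, $k\ge1$, there is a $K$ such that the boundary of each member is covered by at most $K$ sets which are $K$-graphs.
\item[(D2)] For every definable family of subsets of $\R^k$ there is a $K$ with the following property. If $\mu$ is a probability measure with finite support, then there is a set of at most $K$ points of the support which meets every member of measure greater than $1/2$.
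\end{itemize}
The first follows from the decomposition of definable families into L-regular cells \cite[Proposition 1.4]{KurdParu2006} (see also \cite{Pawl2008}), since the boundaries have dimension less than $k$, and an L-regular cell of dimension less than $k$ lies in a Lipschitz graph. The second is the $\epsilon$-net theorem \cite{HausWelz1987}, \cite[Theorem 10.2.4]{Mato2002}, together with the fact that definable families have finite Vapnik--Chervonenkis dimension \cite[Chapter 5]{vdDr1998}.

Let $m=\dim G\ge1$, and let $s$ be the nilpotency step of $G$. Multiply the basis recalled before Lemma \ref{lem.Represent} by a sufficiently divisible integer. Then the group law on $G=\R^m$ is a polynomial with integer coefficients, and $\Z^m\subseteq\Gamma$. The inverse of $y$ is $-y$, and a product of any number of factors is a polynomial of degree at most $s$ in them, with no constant term. In particular $q\Z^m$ is a lattice in $G$ for every integer $q\ge1$. Tameness is preserved when $\Gamma$ is replaced by a smaller lattice, so from now on we assume that
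\[
\Gamma=\Z^m.
\]
We fix a bounded semialgebraic fundamental domain $\Delta$, for example the unit cube in Mal'cev coordinates, and we write $B_M$ for the closed ball of radius $M$ about $0$ in $G$. In this section and the next, $M\ge2$ is an integer. Constants may depend on $d$, $G$, $\Delta$, the degree $D\ge1$, and the definable families involved, but on nothing else. If $y,y'\in B_M$ then $|y^{-1}y'|\le M^{O(1)}$, and therefore
\begin{equation}\label{eqn.CosetCount}
\#(y\Gamma\cap B_M)\le M^{O(1)}\quad\text{for all}\quad y\in G.
\end{equation}

The next lemma is the theorem of Green and Tao, written in our coordinates. Note that a subalgebra of $G$ is also a subgroup.

\begin{lemma}\label{lem.GreenTao}
Let $H\ne\{0\}$ be a subalgebra of $G$ which is spanned by integer vectors in $B_M$, let $1\le q\le M$ be an integer, and put $\Gamma_H=H\cap q\Z^m$. Then $\Gamma_H$ has a fundamental domain in $H$ whose points have norm at most $M^{O(1)}$, and whose Lebesgue measure $v_H$ in $H$ is at least $M^{-O(1)}$. Furthermore, for every polynomial map $h:\R^d\rar H$ of degree at most $D$ and every integer $N\ge1$, one of the following holds.
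\begin{itemize}[itemsep=3bp]
\item[(i)] For every $M$-Lipschitz function $f:H\rar[0,1]$ which vanishes outside $B_M$,
\[
\bigg|\frac1{N^d}\sum_{k\in\{1,\ldots,N\}^d}\ \sum_{\zeta\in\Gamma_H}f(h(k)\zeta)-\frac1{v_H}\int_Hf\bigg|\le\frac1M.
\]
\item[(ii)] There is a nonzero linear form $\chi$ on $H$, of norm at most $M^{O(1)}$, which vanishes on $[H,H]$ and takes integer values on $H\cap\Z^m$, such that $\chi\circ h=\alpha+\beta$. Here $\alpha$ and $\beta$ are polynomials of degree at most $D$, $|\alpha|\le M^{O(1)}$ on $[0,N]^d$, and $D!\,\beta$ has integer coefficients.
\end{itemize}
\end{lemma}
\begin{proof}
We use the terminology of \cite{GreeTao2012}. The result which we need is the equal sides case of \cite[Theorem 8.6]{GreeTao2012}, which is proved in the erratum \cite{GreeTao2014}. It concerns a polynomial sequence on $\Z^d$, adapted to a filtration, in a nilmanifold with a $\delta^{-1}$-rational Mal'cev basis adapted to that filtration. If the sequence is not $\delta$-equidistributed on $\{1,\ldots,N\}^d$, then there is a nontrivial horizontal character of size $O(\delta^{-O(1)})$ whose composition with the sequence, written as $\sum_ja_j\binom kj$, satisfies
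\begin{equation}\label{eqn.Smooth}
\dist(a_j,\Z)\ll\delta^{-O(1)}N^{-(j_1+\cdots+j_d)}\quad\text{for all multi-indices}\quad j\ne0.
\end{equation}
The constants depend only on $d$, the dimension, and the degree of the filtration.

Let $G=G^{(1)}\supseteq G^{(2)}\supseteq\cdots$ be the lower central series, and give $H$ the filtration $H_0=H$, $H_i=H\cap G^{(\lceil i/D\rceil)}$, which has degree at most $sD$. Choose a basis for $H$ from the given integer vectors. By Cramer's rule it is an $M^{O(1)}$-rational weak basis for $H/\Gamma_H$, and the $H_i$ are $M^{O(1)}$-rational with respect to it. By \cite[Proposition A.9]{GreeTao2012} there is an $M^{O(1)}$-rational Mal'cev basis, adapted to the filtration, whose vectors have rational coordinates of height $M^{O(1)}$. The linear and Mal'cev coordinates on $H$ are related, in both directions, by polynomials of bounded degree with coefficients of size $M^{O(1)}$ \cite[Lemma A.2]{GreeTao2012}. The unit cube in Mal'cev coordinates is a fundamental domain, whose volume is that of the parallelepiped spanned by the basis. This proves the first statement.

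By the Baker--Campbell--Hausdorff formula, the Mal'cev coordinate of $h(k)$ along a basis vector in $G^{(a)}\setminus G^{(a+1)}$ has degree at most $aD$. So $h$ is adapted to the filtration \cite[Lemma 6.7]{GreeTao2012}. For $f$ as in (i), the function $y\Gamma_H\mapsto\sum_\zeta f(y\zeta)$ has mean $v_H^{-1}\int_Hf$. By \eqref{eqn.CosetCount} and \cite[Lemma A.4]{GreeTao2012}, its Lipschitz norm is at most $M^{O(1)}$. Therefore (i) holds if $h$ is $\delta$-equidistributed, for a suitable $\delta=M^{-O(1)}$.

Otherwise we obtain a horizontal character. It lifts to a linear form $\chi_0$ of norm at most $M^{O(1)}$, which vanishes on $[H,H]$ and is integer valued on $\Gamma_H$. Take $\chi=q\chi_0$ and $\beta(k)=q\sum_jb_j\binom kj$, where $b_j$ is an integer nearest to $a_j$. Then \eqref{eqn.Smooth} gives the bound for $\alpha=\chi\circ h-\beta$.
\end{proof}

Following \cite{GreeTao2012}, we separate $g$ into a slowly varying part, a part which lies in a subgroup, and a rational part. An \textit{$M$-factorization} of $g$ on an integer cube $P$, with degree $D$ and group $H$, is an identity
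\[
g(x)=e(x)h(x)\gamma(x)
\]
in which $e,h,\gamma:\R^d\rar G$ are polynomial maps of degree at most $D$, and:
\begin{itemize}[itemsep=3bp]
\item[(F1)] We have that $e(x)^{-1}\Delta\subseteq B_M$ for all $x\in P$,
\item[(F2)] The map $h$ takes values in $H$, which is a subalgebra spanned by integer vectors in $B_M$, and
\item[(F3)] There is an integer $1\le q\le M$ such that $q\gamma$ has integer coefficients.
\end{itemize}
Given such a factorization and an integer cube $Q$, we define a measure on $G$ by
\[
\nu_Q(A)=\frac1{|Q|}\sum_{n\in Q\cap\Z^d}\#\left(A\cap h(n)\gamma(n)\Gamma\right).
\]
The next lemma says that, on definable sets, these measures hardly depend on $Q$, unless the group can be made smaller. The sets are allowed to have measure zero in $G$. This matters because an orbit may spend a long time in the boundary of the set $S$.

\begin{lemma}\label{lem.Dichotomy}
Let $\mc A$ be a definable family of subsets of $G$, and let $D\ge1$. There is an integer $C\ge1$ with the following property. For every $M$-factorization of $g$ on $P$, with degree $D$ and group $H$, there is a function $I:\mc A\rar\R$ such that each $Q\in\mc D(P)$ with $\ell(Q)\ge M^C$ satisfies one of the following.
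\begin{itemize}[itemsep=3bp]
\item[(i)] We have that $|\nu_{Q'}(A)-I(A)|\le1/M$, for every child $Q'$ of $Q$ and every $A\in\mc A$ with $A\subseteq B_M$.
\item[(ii)] There is an $M^C$-factorization of $g$ on $Q$, with degree $sD$, whose group has smaller dimension than $H$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $q$ be as in (F3), and put $q_1=q^s$ and $\Gamma_H=H\cap q_1\Z^m$.

\noindent\emph{Step 1: residue classes.} The polynomial map $(n,k,\zeta)\mapsto\gamma(n)^{-1}\zeta\gamma(n+k)$ has coefficients in $q_1^{-1}\Z$, and it vanishes when $k=0$ and $\zeta=0$. So it takes values in $\Gamma$ when $n\in\Z^d$, $k\in q_1\Z^d$, and $\zeta\in q_1\Z^m$. It follows that $\gamma(n)\Gamma$ depends only on the class $r$ of $n$ modulo $q_1$, and that it is a union of cosets $\Gamma_H\xi$.

Suppose that $y\xi\in B_M$ for some $y\in H$. By the first statement of Lemma \ref{lem.GreenTao} (or trivially, if $H=\{0\}$) we can write $y=y_0\zeta$, with $\zeta\in\Gamma_H$ and $|y_0|\le M^{O(1)}$. Then $|\zeta\xi|\le M^{O(1)}$. By \eqref{eqn.CosetCount}, for each $r$ there are at most $M^{O(1)}$ cosets $\Gamma_H\xi\subseteq\gamma(r)\Gamma$ for which this can happen, and we choose representatives $\xi_{r,i}$ for them of norm at most $M^{O(1)}$. For $A\in\mc A$ with $A\subseteq B_M$, put $A_{r,i}=H\cap A\xi_{r,i}^{-1}$. Then, for all $n$ in the class $r$,
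\begin{equation}\label{eqn.Unfold}
\#\left(A\cap h(n)\gamma(n)\Gamma\right)=\sum_i\sum_{\zeta\in\Gamma_H}1_{A_{r,i}}(h(n)\zeta).
\end{equation}
We define $I(A)=q_1^{-d}v_H^{-1}\sum_{r,i}|A_{r,i}|$, where the measure is taken in $H$. If $H=\{0\}$ we use counting measure and $v_H=1$. The values of $I$ on the other members of $\mc A$ play no role.

Let $M_1=M^{C'}$, where $C'\ge s$ is a large integer which will be chosen below. For a child $Q'$ of $Q$ put $N=\lfloor\ell(Q')/q_1\rfloor$. Each residue class contains a progression
\[
\{n_0+q_1k:k\in\{1,\ldots,N\}^d\}\subseteq Q',
\]
and these $q_1^d$ progressions cover all but a proportion $O(q_1/\ell(Q))$ of $Q'\cap\Z^d$. If $H=\{0\}$ then \eqref{eqn.Unfold} is constant on each class, and (i) follows from \eqref{eqn.CosetCount} when $C$ is large. Otherwise we apply Lemma \ref{lem.GreenTao}, with $M_1$ and $q_1$ in place of $M$ and $q$, to each of the maps $k\mapsto h(n_0+q_1k)$.

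\noindent\emph{Step 2: the equidistributed case.} Suppose that the first alternative of that lemma holds for all of the progressions, in all of the children. Identify $H$ isometrically with $\R^{\dim H}$. Regarding the isometry and $\xi_{r,i}$ as parameters, the sets $A_{r,i}$ belong to a fixed definable family, and they lie in a ball of radius $M^{O(1)}$ about $0$. By (D1) and Fubini's theorem, the $M_1^{-1}$-neighborhood of the boundary of $A_{r,i}$ in $H$ has measure at most $M^{O(1)}/M_1$. The $M_1$-Lipschitz functions
\[
\min\left(1,M_1\dist(\cdot,H\setminus A_{r,i})\right)\quad\text{and}\quad\max\left(0,1-M_1\dist(\cdot,A_{r,i})\right)
\]
lie below and above $1_{A_{r,i}}$, agree outside this neighborhood, and vanish outside $B_{M_1}$ if $C'$ is large. Inserting them in \eqref{eqn.Unfold}, and using \eqref{eqn.CosetCount} for the points outside the progressions, we obtain
\[
|\nu_{Q'}(A)-I(A)|\le M^{O(1)}\left(\frac1{M_1}+\frac1{\ell(Q)}\right),
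\]
with an exponent which does not depend on $C'$. We now fix $C'$ so that the first term is at most $1/(2M)$. Then (i) holds provided that $C\ge C'$.

\noindent\emph{Step 3: the remaining case.} Suppose that the second alternative holds for some progression. Substituting $k=(x-n_0)/q_1$, we obtain $\chi\circ h=\alpha+\beta$, where $D!\,q_1^D\beta$ has integer coefficients, and $|\alpha|\le M^{O(1)}$ on $n_0+[0,q_1N]^d$. This cube meets $Q$, and its side is at least $\ell(Q)/4$. Since $\alpha$ has degree at most $D$, it follows that $|\alpha|\le M^{O(1)}$ on all of $Q$.

Let $v_1,v_2,\ldots$ be the vectors in (F2), numbered so that $\chi(v_1)\ne0$, and put
\[
e'(x)=\frac{\alpha(x)}{\chi(v_1)}v_1,\qquad\gamma'(x)=\frac{\beta(x)}{\chi(v_1)}v_1,\qquad h'(x)=e'(x)^{-1}h(x)\gamma'(x)^{-1}.
\]
Since $\chi$ vanishes on $[H,H]$, it is a group homomorphism from $H$ to $\R$. So $h'$ takes values in the proper subalgebra $\ker\chi$, which is spanned by the integer vectors $\chi(v_1)v_i-\chi(v_i)v_1$, of norm at most $M^{O(1)}$. We have that $|e'|\le M^{O(1)}$ on $Q$, and the coefficients of $\gamma'\gamma$ have the common denominator $(D!\,q_1^Dq\,|\chi(v_1)|)^s$. Therefore, if $C$ is large, $g=(ee')h'(\gamma'\gamma)$ is the factorization required in (ii).
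\end{proof}

\section{The trees: proof of Theorem \ref{thm.Weight}}\label{sec.Proof}

We first explain how to separate the boundaries of a large number of definable sets. Given a definable family $(Z_a)$ of subsets of $\R^d$ and a cube $Q$, let $A(Q)$ be the set of parameters $a$ for which $Q$ meets both $Z_a$ and its complement. The sets $A(Q)$ form a definable family, and $A(Q')\subseteq A(Q)$ when $Q'\subseteq Q$.

\begin{lemma}\label{lem.Cut}
There is a $K$, depending only on the family $(Z_a)$, with the following property. Let $P$ be an integer cube, let $\mu$ be a finitely supported measure on the parameter space, and let $j\ge0$ be an integer. Then $\mc D(P)$ has a partition into trees, of depth at most $Kj+1$, in which each tree is either $K$-thin or of the form $\mc D(Q)$, with $\mu(A(Q))\le2^{-j}\mu(A(P))$.
\end{lemma}
\begin{proof}
We use induction on $j$. If $j=0$ or $\mu(A(P))=0$, the single tree $\mc D(P)$ will do. Otherwise apply (D2) to the sets $A(Q)$ and the normalized restriction of $\mu$ to $A(P)$. This gives a bounded number of parameters $a_i$ such that every cube $Q\subseteq P$ for which $A(Q)$ contains no $a_i$ satisfies
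\begin{equation}\label{eqn.Halve}
\mu(A(Q))\le\mu(A(P))/2.
\end{equation}
By (D1), the boundaries of the sets $Z_{a_i}\cap P$ are covered by $K$-graphs $E_1,\ldots,E_K$, where $K$ depends only on the family. Since cubes are connected, a cube $Q\subseteq P$ which misses all of these graphs satisfies \eqref{eqn.Halve}.

The cubes of $\mc D(P)$ whose closures meet $E_1$, if there are any, form a $K$-thin tree. Removing it leaves a union of sets $\mc D(Q)$, where the cubes $Q$ are disjoint and miss $E_1$. In each of these sets we do the same with $E_2$, and we continue in this way up to $E_K$. We have then removed a collection of $K$-thin trees of depth at most $K$. What remains is a union of sets $\mc D(Q)$, for disjoint cubes $Q$ which satisfy \eqref{eqn.Halve}, and we apply the inductive hypothesis to each of them.
\end{proof}

Now let $\Phi$, $g$, and $w$ be as in Theorem \ref{thm.Weight}.

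\begin{proposition}\label{prop.Depth}
For all integers $k\ge0$ and $D\ge1$ there is a constant $K$ with the following property. If $\epsilon>0$, $M\ge12/\epsilon$, and $g$ has an $M$-factorization on $P$ with degree $D$ and a group of dimension at most $k$, then there is an $(\epsilon,K)$-decomposition for $w$ on $P$ of depth at most $K\log M$. The constant $K$ depends on $\Phi$ only through its tame family.
\end{proposition}
\begin{proof}
Let $g=eh\gamma$ be the factorization. For $(y,t)\in G\times\R$ put
\[
Z_{y,t}=\{x\in\R^d:e(x)y\in\Delta\ \text{ and }\ \Phi(x,e(x)y\Gamma)>t\}.
\]
If we regard the coefficients of $e$ and the parameters of $\Phi$ as further parameters, these sets belong to one definable family, which does not depend on $g$, $P$, or $M$. For a cube $Q\subseteq P$ let $A(Q)\subseteq G\times\R$ be as above, and for $x\in P$ let $A_x=\{(y,t):x\in Z_{y,t}\}$. The subsets of $G$ obtained from $A(Q)$ and $A_x$ by fixing $t$ also belong to one definable family $\mc A$, and by (F1) they lie in $B_M$.

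Let $C$ be given by Lemma \ref{lem.Dichotomy} for $\mc A$ and $D$. Call a cube in $\mc D(P)$ \textit{good} if it has side at least $M^C$ and satisfies part (i) of that lemma. Let $T$ be the set of good cubes all of whose ancestors in $\mc D(P)$ are good. This is either empty or a tree with top $P$.

\noindent\emph{The cubes outside $T$.} The set $\mc D(P)\setminus T$ is a union of sets $\mc D(Q)$, for disjoint cubes $Q$ which are not good. If $\ell(Q)<M^C$, we partition $\mc D(Q)$ into trees with one member. These are thin, and the depth is $O(\log M)$. Otherwise $Q$ satisfies part (ii) of Lemma \ref{lem.Dichotomy}, which cannot happen if $k=0$. By induction on $k$, there is then an $(\epsilon,O(1))$-decomposition on $Q$, of depth $O(\log M^C)=O(\log M)$.

\noindent\emph{The cubes in $T$.} Suppose that $T$ is not empty. Let $\omega$ be the uniform probability measure on $\{0,1/M,\ldots,(M-1)/M\}$, and let $\mu_Q$ be the restriction of $\nu_Q\times\omega$ to $B_M\times\R$. The measure $\nu_Q$ is the average of the measures of the children of $Q$, so the estimate in Lemma \ref{lem.Dichotomy}(i) holds for all members and all leaves of $T$, including $P$. Averaging over $t$, we find that every member or leaf $Q'$ of $T$ satisfies
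\begin{equation}\label{eqn.Stable}
|\mu_{Q'}(A)-\mu_P(A)|\le2/M,\quad\text{whenever $A$ is one of the sets $A(Q)$ or $A_x$.}
\end{equation}

By \eqref{eqn.CosetCount}, $\mu_P$ has finite support and total mass at most $M^{O(1)}$. So Lemma \ref{lem.Cut}, with $j=O(\log M)$, gives a partition of $\mc D(P)$, of depth $O(\log M)$, into $O(1)$-thin trees and trees $\mc D(Q)$ with $\mu_P(A(Q))\le1/M$. We intersect these trees with $T$. This preserves thinness and does not increase the depth. It remains to show that, for a tree of the second kind, $\osc(T\cap\mc D(Q))\le\epsilon$.

For each $n\in\Z^d$ there is exactly one $y\in h(n)\gamma(n)\Gamma$ with $e(n)y\in\Delta$, and it satisfies $e(n)y\Gamma=g(n)\Gamma$. Therefore
\[
\bigg|w(n)-\sum_{y\in h(n)\gamma(n)\Gamma}\omega\{t:n\in Z_{y,t}\}\bigg|\le\frac1M.
\]
Fix $x\in Q$. For $n\in Q$, the conditions $n\in Z_{y,t}$ and $x\in Z_{y,t}$ are equivalent unless $(y,t)\in A(Q)$. Let $Q'$ be a member or a leaf of $T\cap\mc D(Q)$, so that $Q'\subseteq Q$ and $Q'$ is also a member or a leaf of $T$. Averaging over $n\in Q'$, we obtain
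\[
|w_{Q'}-\mu_{Q'}(A_x)|\le1/M+\mu_{Q'}(A(Q)).
\]
By \eqref{eqn.Stable} we have that $\mu_{Q'}(A(Q))\le3/M$, and a second use of \eqref{eqn.Stable} gives $|w_{Q'}-\mu_P(A_x)|\le6/M$. The number $\mu_P(A_x)$ does not depend on $Q'$, so $\osc(T\cap\mc D(Q))\le12/M\le\epsilon$.

Together, the partitions of $T$ and of $\mc D(P)\setminus T$ form the required decomposition.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm.Weight}:} Fix an integer $M_0\ge12$ with $\Delta\subseteq B_{M_0}$. For $j\ge1$ put $M=2^jM_0$. Taking $e=\gamma=0$, $h=g$, and $H=G$ gives an $M$-factorization of $g$ on every integer cube $P$. By Proposition \ref{prop.Depth}, with $k=m$, there is a $(2^{-j},K)$-decomposition for $w$ on $P$ of depth at most $N_j=K\log(2^jM_0)$. Here $K$ depends only on $d,D,G/\Gamma$, and the tame family. Since $\sum_j2^{-j}N_j<\infty$, Proposition \ref{prop.Criterion} gives the homeomorphism $F$. This proves Theorem \ref{thm.Weight}, and with it Theorems \ref{thm.Main}, \ref{thm.Nil}, and \ref{thm.Jacobian} and Corollary \ref{cor.CPS}.\qed

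\section{Division: proof of Proposition \ref{prop.Division}}\label{sec.Division}

Note that $k(m,n)$ is the sum of $n^2+1$ and the least nonnegative residue of $m$ modulo $n^2+1$, so it is positive. The set $\Lambda$ lies between $2\Z\times\Z$ and $\Z^2$, so it is a Delone set. We show that it contains every finite pattern which these inclusions allow. The idea is that of G\"odel's coding of finite sequences by remainders.

Let $R\ge2$, and let $\Omega\subseteq\{0,\ldots,R-1\}^2$ contain all points of this square with even first coordinate. The polynomials
\[
k_{ij}(N)=(N+j)^2+1+i,\qquad0\le i,j<R,
\]
are distinct, monic, and irreducible over $\Q$. So there is an even integer $b>0$, depending only on $R$, which for every integer $N$ is divisible by the greatest common divisor of any two of the numbers $k_{ij}(N)$ with different indices. Take $N\ge2(R+b)$. For $(i,j)\in\Omega$ let $c_{ij}=0$, and for the other pairs choose an integer $c_{ij}$ with $1/2\le(bc_{ij}+i)/k_{ij}(N)<1$. The congruences
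\[
m_0\equiv0\pmod2,\qquad m_0\equiv bc_{ij}\pmod{k_{ij}(N)},
\]
are compatible in pairs, so they have a common solution $m_0$. Since $c_{0j}=0$, the number $(N+j)^2+1$ divides $m_0$. Therefore $k(m_0+i,N+j)=k_{ij}(N)$, and
\[
\left\{\frac{m_0+i}{k(m_0+i,N+j)}\right\}=\frac{bc_{ij}+i}{k_{ij}(N)}.
\]
It follows that $(m_0+i,N+j)\in\Lambda$ if and only if $(i,j)\in\Omega$.

By \cite[Theorem 1.2]{BuraKlei1998}, there is a continuous function $\rho:[0,1]^2\rar[1/2,1]$ which is not the Jacobian of any BL map. Divide $\{0,\ldots,R-1\}^2$ into blocks of side about $R^{1/2}$, and in each block fill a proportion of the odd columns which approximates the corresponding value of $2\rho-1$. This gives patterns $\Omega_R$ for which the measures $R^{-2}\sum_{x\in\Omega_R}\delta_{x/R}$ converge weakly to $\rho\,\mr dx$. Each of them occurs in $\Lambda$, so $\Lambda$ encodes $\rho$ in the sense of \cite[Section 3.3]{SmilSolo2026}. By \cite[Lemma 2.1]{BuraKlei1998}, in the form given in \cite[Proposition 3.13]{SmilSolo2026}, a Delone set which encodes such a density is not rectifiable.\qed

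\end{document}
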